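\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\one}{\mathbf 1}

\title{Sharp uniform estimates for multilinear multipliers\\ under a change of metric in each variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the multilinear multipliers with symbol $m(A_1\xi_1,\dots,A_n\xi_n)$, where $m$ is a Coifman--Meyer symbol and the $A_j$ are arbitrary invertible matrices. For all exponents $0<p_j\le\infty$ we find, up to constants independent of the matrices, the best bound on products of Hardy and Lebesgue spaces, including the weak type and $BMO$ endpoints. It is $1+\log\kappa$ for an explicit condition number $\kappa$. The case of scalar matrices answers a question of Bernicot.
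\end{abstract}

\section{Introduction}

This paper determines how the norm of a multilinear multiplier depends on the metrics put on its frequency variables. We begin with the definitions. Let $n\ge2$ and $d\ge1$. We write $\mathcal M_N$ for the class of functions $m\in C^N(\R^{nd}\setminus\{0\})$ with
$$|\partial^\alpha m(\eta)|\le|\eta|^{-|\alpha|},\qquad|\alpha|\le N.$$
For $A=(A_1,\dots,A_n)\in GL_d(\R)^n$ and Schwartz functions $f=(f_1,\dots,f_n)$, set
$$T_{m,A}f(x)=\frac1{(2\pi)^{nd}}\int_{\R^{nd}}e^{ix\cdot(\xi_1+\dots+\xi_n)}\,m(A_1\xi_1,\dots,A_n\xi_n)\prod_{j=1}^n\widehat{f_j}(\xi_j)\,d\xi .$$
The Hardy quasi-norm attached to the metric $|B\xi|$ is
$$\|g\|_{H^q_B}=\Big\|\sup_{t>0}\big|e^{-t|BD|^2}g\big|\Big\|_q=|\det B|^{1/q}\,\|g\circ B^t\|_{H^q}.$$
When $B$ is scalar, this is the usual $H^q$ quasi-norm.

Throughout, $0<p_j\le\infty$, $\frac1p=\sum_j\frac1{p_j}$ and
$$F=\{j:\ p_j<\infty\}.$$
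We consider estimates from $X_1\times\dots\times X_n$ to $Y$ in three cases:
\begin{itemize}
\item[(i)] $p<\infty$ and $Y=L^p$, with $X_j=H^{p_j}_{A_j}$ if $p_j\le1$ and $X_j=L^{p_j}$ if $p_j>1$;
\item[(ii)] $p<\infty$ and $Y=L^{p,\infty}$, with $X_j=H^{p_j}_{A_j}$ if $p_j<1$ and $X_j=L^{p_j}$ if $p_j\ge1$;
\item[(iii)] $p=\infty$ and $Y=BMO$, with $X_j=L^\infty$.
\end{itemize}
Operator norms are computed on Schwartz functions. The estimates then extend to $X_j$ for $j\in F$ by density, and to $L^\infty_c$ for $j\notin F$ by mollification and Fatou's lemma.

For fixed $A$ these estimates belong to the multilinear Calder\'on--Zygmund theory \cite{CM,KS,GT,GK}. Uniformity has mostly been studied for scalar matrices $A_j=\lambda_jI$. Muscalu, Tao and Thiele \cite{MTT} proved it for paraproducts when $1<p_j,p<\infty$. Uniform paraproduct estimates on Lebesgue spaces with $p\le 1$ are due to Li \cite{Li} and, recently, to Guo, Li and Zhan \cite{GLZ}. For Hardy spaces and infinite exponents the reference result is the following one.

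\begin{thm}[Bernicot {\cite[Theorem 1.3]{Ber}}]\label{thm:B}
Let $A_j=\lambda_jI$, and let $\gamma$ be the sum of the $1/p_j$ over the indices with $|\lambda_j|\simeq\max_l|\lambda_l|$. The estimates above are uniform in $\lambda$ if {\rm a)} all the $p_j$ are finite, or {\rm b)} $\gamma\ge1/2$. They are not uniform if $p<\infty$ and $\gamma=0$.
\end{thm}

Three questions remain. Is it necessary that a) or b) hold? This is asked at the end of \cite{Ber}. How fast does the norm grow when uniformity fails? And what happens when the metrics are not proportional to each other?

The last question is of a different nature, because the twisted paraproduct is a limit of operators $T_{m,A}$ with $n=d=2$. Kova\v c \cite{Kov}, using also \cite{Ber2}, bounded that operator for $1<p_1,p_2<\infty$ and $p<2$. The range $p\ge2$ is recorded as open in \cite{LS}. For odd homogeneous kernels and $1<p_1,p_2,p<\infty$, Li, Liu, Wang and Wu \cite{LLWW} deduce bilinear bounds, uniform in the linear maps, from their estimates for the triangular Hilbert transform.

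We answer the three questions together. Define
$$\kappa(A)=\sup_{\xi\ne0}\frac{\max_{1\le j\le n}|A_j\xi|}{\max_{j\in F}|A_j\xi|}\quad\text{if }p<\infty,\qquad\quad
\kappa(A)=\max_{j,l}\|A_l\|\,\|A_j^{-1}\|\quad\text{if }p=\infty .$$

\begin{thm}\label{thm:main}
Let $N$ be large enough in terms of $d,n,p_1,\dots,p_n$. In each of the cases {\rm(i), (ii), (iii)}, and for every $A\in GL_d(\R)^n$,
$$C^{-1}\big(1+\log\kappa(A)\big)\le\sup_{m\in\mathcal M_N}\|T_{m,A}\|_{X_1\times\dots\times X_n\to Y}\le C\big(1+\log\kappa(A)\big),$$
where $C$ depends only on $d,n,N$ and the exponents.
\end{thm}

\begin{cor}\label{cor:scalar}
In the setting of Theorem \ref{thm:B}, the best bound is comparable to
$$1+\log\frac{\max_j|\lambda_j|}{\max_{j\in F}|\lambda_j|}\quad\text{if }p<\infty,\qquad\quad 1+\log\frac{\max_j|\lambda_j|}{\min_j|\lambda_j|}\quad\text{if }p=\infty.$$
For $p<\infty$ the estimates are therefore uniform if and only if $\gamma>0$.
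\end{cor}

So it is not necessary that a) or b) hold. The theorem also describes the degenerate metrics.

\begin{cor}\label{cor:sing}
Let $A_1,\dots,A_n$ be any real $d\times d$ matrices, not all zero, and let $1<p_j\le\infty$ and $p<\infty$. The operators $T_{m,A}$, $m\in\mathcal M_N$, are all bounded from $L^{p_1}\times\dots\times L^{p_n}$ to $L^p$ if and only if $\bigcap_{j\in F}\ker A_j\subset\ker A_l$ for every $l$.
\end{cor}

\begin{rem}
The inputs with finite exponent only have to control the others jointly. For instance, on $\R^2$ the trilinear symbols $m(\xi_1\cdot e_1,\xi_2\cdot e_2,\xi_3)$ give operators that are bounded on $L^{p_1}\times L^{p_2}\times L^\infty$ for all $1<p_1,p_2<\infty$. This has no scalar analogue. When all the exponents are finite, Corollary \ref{cor:sing} contains the twisted paraproducts of every order.
\end{rem}

\begin{rem}
The proof borrows several ideas. The telescoping of box norms, and the use of the square function of Jones, Seeger and Wright \cite{JSW} to reach a dyadic model, come from \cite{Kov}. The passage from two functions to $n$ functions is the sewing argument of rough path theory \cite{Ly}; see \cite{KZ} for its link with martingale paraproducts. We lift to a product space by Calder\'on's transference. The exponents are lowered by a separate Calder\'on--Zygmund decomposition of each input, in the spirit of \cite{Ber,Ber2}.
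\end{rem}

In Section \ref{sec:model} we introduce model operators and prove the lower bound. In Section \ref{sec:mart} we prove, with martingales, a local estimate for bounded inputs. In Section \ref{sec:CZ} we deduce the upper bound for the model operators; the joint control of the $L^\infty$ inputs comes from the Loomis--Whitney inequality. In Section \ref{sec:dec} we return to general symbols.

\section{The model operators and the lower bound}\label{sec:model}

Implicit constants may depend on $d,n,N$, on the exponents and on $\varepsilon$, but never on $A$. We write $\Lambda=1+\log\kappa(A)$.

For $S\in GL_d(\R)$, the substitution $f_j\to f_j\circ S$, $A_j^t\to S^{-1}A_j^t$ replaces $T_{m,A}f$ by $(T_{m,A}f)\circ S$. If $p<\infty$, it changes neither the operator norm nor $\kappa$. Among the columns of the matrices $A_j^t$, $j\in F$, choose $d$ whose determinant has the largest modulus, and let $S$ be the matrix that they form. By Cramer's rule, when $p<\infty$ we may and do assume that
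\begin{equation}\label{norm}
\begin{aligned}
&\text{each of $e_1,\dots,e_d$ is a column of some $A_j^t$ with $j\in F$,}\\
&\text{the entries of the $A_j$ with $j\in F$ have modulus at most $1$.}
\end{aligned}
\end{equation}
Then $\max_{j\in F}|A_j\xi|\simeq|\xi|$, and so $\max_j\|A_j\|\simeq\kappa$.

\begin{df}
Fix a large integer $N_0$ with $(d+N_0+1)p>2d$. A \emph{bump} is a smooth function supported in $[-1,1]^d$ whose derivatives of order at most $N_0+1$ are bounded by $1$. Let $\phi^1,\dots,\phi^n$ be bumps, at least one of which has integral zero. Let $(c_k)_{k\in\Z}$ be finitely supported with $|c_k|\le1$. For an interval $I\subset\Z$, set
$$\Phi^j_kg(x)=\int\phi^j(y)\,g(x-2^kA_j^ty)\,dy,\qquad U_If=\sum_{k\in I}c_k\prod_{j=1}^n\Phi^j_kf_j .$$
We call $U=U_\Z$ a \emph{model operator}.
\end{df}

Cubes have sides parallel to the axes. A \emph{$j$-cube} is a set $P=A_j^tP_0$, where $P_0$ is a cube. We write $\ell(P)$ for the side of $P_0$ and $cP$ for the concentric dilate, and we call $P$ dyadic if $P_0$ is. Note that
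\begin{equation}\label{supp}
\Phi^j_kb=0\ \text{ outside }3P,\qquad\text{if $b$ is supported in $P$ and }2^k<\ell(P).
\end{equation}
The other scales are handled by a standard lemma.

\begin{lem}\label{lem:tail}
Let $\mathcal P$ be a family of $j$-cubes such that the $cP$ are pairwise disjoint, for a fixed $c>0$. Let $b_P$ be supported in $P$, with $\|b_P\|_1\le|P|$ and with vanishing moments up to order $r$, where $0\le r\le N_0$. Then, for $d/(d+r+1)<q<\infty$,
$$\Big\|\sum_{P\in\mathcal P}\ \sum_{k:\,2^k\ge\ell(P)}|\Phi^j_kb_P|\Big\|_q\lesssim\Big(\sum_{P\in\mathcal P}|P|\Big)^{1/q}.$$
\end{lem}

\begin{proof}
By a change of variables we may take $A_j=I$. Taylor's formula gives $|\Phi^j_kb_P|\lesssim(2^{-k}\ell(P))^{d+r+1}$, and this function is supported within distance $C2^k$ of $P$. So the inner sum is $O((M\one_{cP})^\theta)$, where $M$ is the Hardy--Littlewood maximal operator and $\theta=(d+r+1)/d$. Apply the Fefferman--Stein inequality in $L^{q\theta}(\ell^\theta)$.
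\end{proof}

We first settle the negative half of the theorem. Multilinear Riesz transforms already produce the logarithm.

\begin{prop}\label{prop:lower}
The lower bound of Theorem \ref{thm:main} holds.
\end{prop}

\begin{proof}
Fix a Schwartz function $\varphi$ with spectrum in the unit ball, with $\varphi(0)=1$ and $|\varphi|\ge1/2$ on the unit ball. For $\lambda>2$ the function
$$u(t)=\int_{2/\lambda\le|s|\le1}e^{ist}\,\frac{ds}s$$
is bounded by an absolute constant. Some of the $L^\infty$ inputs below are not Schwartz functions, but their Fourier transforms are compactly supported finite measures. We may multiply them by $\varphi(\varepsilon x)$ and let $\varepsilon\to0$. The outputs converge locally uniformly, because the symbols are continuous at the frequencies that occur.

\emph{The case $p<\infty$.} For $j\in F$ let $f_j(x)=e^{ix\cdot\zeta_j}\varphi(x)$, where $|A_j\zeta_j|=2d$. Since $\|A_j\|\le d$, the functions $\eta\mapsto e^{-t|A_j(\zeta_j+\eta)|^2}\widehat\varphi(\eta)$ are bounded in $C_c^\infty$ uniformly in $t>0$. Hence $\|f_j\|_{X_j}\lesssim1$. Taking $m=1$ and the other inputs equal to $1$ gives the lower bound $\gtrsim1$.

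We may thus assume that $\lambda=\max_j\|A_j\|\simeq\kappa$ is large. Then $A_l\xi=\lambda e$ for some $l\notin F$ and some unit vectors $\xi,e$. Take $f_l(x)=u(x\cdot\xi)$, the remaining $L^\infty$ inputs equal to $1$, and
$$m(\eta)=\frac{\eta_l\cdot e}{|\eta|}.$$
A fixed multiple of $m$ lies in $\mathcal M_N$. At the frequencies that occur, $\eta$ is $s\lambda e$ in the $l$-th slot plus a vector of length $O(1)$. So $m(\eta)=\operatorname{sgn}s+O(1/(\lambda|s|))$, and for $|x|\le1$
$$T_{m,A}f(x)=\prod_{j\in F}f_j(x)\int_{2/\lambda\le|s|\le1}e^{isx\cdot\xi}\,\frac{ds}{|s|}+O(1)=2\log\lambda\prod_{j\in F}f_j(x)+O(1).$$
Thus $\|T_{m,A}f\|_{p,\infty}\gtrsim\log\lambda$, which covers (i) and (ii).

\emph{The case $p=\infty$.} The class $\mathcal M_N$ is dilation invariant, so we may multiply all the matrices by a common scalar. We then have $|A_j\zeta|=1$ and $A_l\xi=\lambda e$ with $\lambda=\kappa$, for some $j,l$ and some unit vectors $\zeta,\xi,e$. Start with all the inputs equal to $1$ and multiply $f_j$ by $e^{ix\cdot\zeta}$. With $m=1$ this gives the lower bound $\gtrsim1$. If $\lambda$ is large, also multiply $f_l$ by $u(x\cdot\xi)$; the case $j=l$ is allowed. The previous computation gives $T_{m,A}f(x)=2e^{ix\cdot\zeta}\log\lambda+O(1)$ on the unit ball, so $\|T_{m,A}f\|_{BMO}\gtrsim\log\lambda$.
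\end{proof}

\section{The study of $U$ with martingales}\label{sec:mart}

In this section we prove the following local estimate.

\begin{thm}\label{thm:local}
Let $Q$ be a cube and let $k_0\in\Z$ satisfy $2^{k_0}\max_j\|A_j\|\le\ell(Q)$. For $2\le q<\infty$,
$$\Big\|\sup_{I\subset(-\infty,k_0]}|U_If|\Big\|_{L^q(Q)}\lesssim|Q|^{1/q}\prod_{j=1}^n\|f_j\|_\infty .$$
\end{thm}

We first work on $\{-1,1\}^{\mathbb N}$ with the uniform probability, and with real functions. Each coordinate $k\ge1$ has a colour $\chi(k)\in\{1,\dots,n\}$. Let $E^j_k$ be integration in the coordinates that have colour $j$ and index greater than $k$. This is the conditional expectation on a $\sigma$-algebra $\mathcal F^j_k$, which increases with $k$. Put $D^j_k=E^j_k-E^j_{k-1}$. It vanishes unless $\chi(k)=j$, and $|D^j_kf|$ is $\mathcal F^j_{k-1}$-measurable.

Time runs up to a finite horizon $K$, and no constant depends on $K$ or $\chi$. We write $S_jf=(\sum_{k\le K}|D^j_kf|^2)^{1/2}$, and we use the Burkholder and Doob inequalities freely.

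\begin{prop}\label{prop:two}
Let $\Pi(f,g)=\sum_{1\le l<k\le K}D^1_lf\,D^2_kg$. If $S_1f\le1$ and $S_2g\le1$, then $\|\Pi(f,g)\|_q\lesssim1$ for every $q<\infty$. The same holds for any two distinct colours.
\end{prop}

\begin{proof}
Freeze the coordinates of the other colours. Write a point as $(x,y)$, where $x$ collects the coordinates of colour $1$ and $y$ those of colour $2$. We may assume $E^1_0f=0$. With $u^0_k=E^1_kf$ we then have $\Pi(f,g)=\sum_ku^0_kD^2_kg$. Until Step 4 we also assume that $|u^0_k|\le1$ for all $k\le K$.

Let $h$ be a weight with $1\le h\le L$ and $\int h\le2$. We are going to prove
\begin{equation}\label{goal}
\Big|\int h\,\Pi(f,g)\Big|\lesssim L^\varepsilon\qquad\text{for every }\varepsilon>0.
\end{equation}
Put $h^j_k=E^j_kh$ and
$$\alpha=1+\|S_1h\|_1+\|S_2h\|_1\lesssim\|h\|_{1+\varepsilon}\lesssim L^\varepsilon .$$
The conditional expectations for the measure with density $h$ are
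$$P_kv=E^1_k(hv)/h^1_k,\qquad R_kv=E^2_k(hv)/h^2_k .$$
They are orthogonal projections in $L^2(h)$ and contractions in $L^\infty$. For $\nu\ge1$ let $u^\nu_k=R_ku^{\nu-1}_k$ if $\nu$ is odd, and $u^\nu_k=P_ku^{\nu-1}_k$ if $\nu$ is even. All these functions are bounded by $1$. For a scalar or vector valued sequence $u=(u_k)$ set
$$[u]=\Big(\sum_{k=1}^K\|u_k-u_{k-1}\|^2_{L^2(h)}\Big)^{1/2}.$$
We have $[u^0]\le\sqrt2$, and the main task is to bound $[u^1]$.

\medskip\noindent\emph{Step 1: a bound with a polynomial loss.} We claim that
\begin{equation}\label{poly}
[u^{\nu+1}]\le[u^\nu]+CL^5\qquad(\nu\ge1).
\end{equation}
We treat even $\nu$; for odd $\nu$ the two colours are exchanged. Write $v_k=u^{\nu-1}_k$, which is $\mathcal F^2_k$-measurable and bounded by $1$. We have
$$u^{\nu+1}_k-u^{\nu+1}_{k-1}=R_k(u^\nu_k-u^\nu_{k-1})+(R_k-R_{k-1})P_{k-1}v_{k-1},$$
and, for any function $u$,
$$(R_k-R_{k-1})u=\frac{D^2_k(hu)-(R_{k-1}u)\,D^2_kh}{h^2_k}.$$
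Since $\sum_k\|D^2_kh\|_2^2\le L^2$, it is enough to show that
\begin{equation}\label{box}
\sum_{\chi(k)=2}\|D^2_k(hP_{k-1}v_{k-1})\|_2^2\lesssim L^8 .
\end{equation}
Let $(x',y')$ be obtained from a random point $(x,y)$ by resampling the coordinates of index greater than $k$, and put
$$B_k=\E\,\frac{h(x,y)h(x',y)h(x,y')h(x',y')}{h^1_k(x,y)\,h^1_k(x,y')} .$$
Let $B^0_k$ be the same expression without the denominator. Both numbers lie in $[0,L^4]$.

Suppose that $\chi(k)=2$. From time $k-1$ to time $k$, neither $h^1$ nor the law of $(x,x')$ changes. With $G_{x,x'}(y)=h(x,y)h(x',y)/h^1_k(x,y)$ we therefore have
$$B_k-B_{k-1}=\E_{x,x'}\big(\|E^2_kG_{x,x'}\|_2^2-\|E^2_{k-1}G_{x,x'}\|_2^2\big)=\E_{x,x'}\|D^2_kG_{x,x'}\|_2^2 .$$
Multiplication by $v_{k-1}(x',\cdot)$ commutes with $D^2_k$, so
$$D^2_k(hP_{k-1}v_{k-1})(x,y)=\E_{x'\mid x}\big[v_{k-1}(x',y)\,D^2_kG_{x,x'}(y)\big].$$
By Cauchy--Schwarz, the $k$-th term of \eqref{box} is at most $B_k-B_{k-1}$.

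The same computation shows that $B^0_k$ is nondecreasing at the steps of both colours. Suppose now that $\chi(k)=1$, and let $\gamma_k=E^1_k[h(\cdot,y)h(\cdot,y')]$. The law of $(y,y')$ does not change at this step, and
$$B^0_k-B^0_{k-1}=\E|\gamma_k-\gamma_{k-1}|^2,\qquad B_k=\E\,\frac{\gamma_k(x)^2}{h^1_k(x,y)\,h^1_k(x,y')}.$$
For fixed $y,y'$, the triple $(\gamma_k,h^1_k(\cdot,y),h^1_k(\cdot,y'))$ is a martingale with values in $[1,L^2]\times[1,L]^2$. On this set the Hessian of $(\gamma,a,a')\mapsto\gamma^2/(aa')$ is $O(L^4)$. The linear term in Taylor's formula has mean zero, so
$$|B_k-B_{k-1}|\lesssim L^4\big(B^0_k-B^0_{k-1}+\|D^1_kh\|_2^2\big).$$
These errors have sum $O(L^8)$. Telescoping $B_k$ now gives \eqref{box}, and hence \eqref{poly}.

\medskip\noindent\emph{Step 2: reducing the loss by analyticity.} For complex $z$ with $|z|<1$ let
$$w_k(z)=\Big(\sum_{\nu\text{ even}}z^\nu u^\nu_k,\ \sum_{\nu\text{ odd}}z^\nu u^\nu_k\Big)\in L^2(h)\oplus L^2(h).$$
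By \eqref{poly},
\begin{equation}\label{disc}
[w(z)]\lesssim H:=2+[u^1]+L^5\qquad(|z|\le1/2).
\end{equation}
For real $z\in[-1/2,1/2]$ there is a much better bound, which comes from the energy identity for Galerkin approximations. Let $\sigma(u,v)=(v,u)$ and $\mathfrak b(w,\tilde w)=\langle w-z\sigma w,\tilde w\rangle$. This form is symmetric, and $\mathfrak b(w,w)\ge\frac12\|w\|^2$. With $\mathbf f_k=(u^0_k,0)$, the definition of $w_k$ gives $(P_k\oplus R_k)(w_k-z\sigma w_k)=\mathbf f_k$. So $\mathfrak b(w_k,w_l)=\langle\mathbf f_k,w_l\rangle$ for $l\le k$, and
$$\mathfrak b(w_k-w_{k-1},w_k-w_{k-1})=\langle\mathbf f_k,w_k\rangle-\langle\mathbf f_{k-1},w_{k-1}\rangle-2\langle\mathbf f_k-\mathbf f_{k-1},w_{k-1}\rangle .$$
The first two terms telescope to $O(1)$. The first component $w^{(1)}_{k-1}$ of $w_{k-1}$ is $\mathcal F^1_{k-1}$-measurable and bounded by $2$. Hence
$$\sum_k|\langle\mathbf f_k-\mathbf f_{k-1},w_{k-1}\rangle|=\sum_k\Big|\int w^{(1)}_{k-1}\,D^1_kf\,D^1_kh\Big|\le2\int S_1f\,S_1h\le2\alpha .$$
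We obtain
\begin{equation}\label{segment}
[w(z)]\lesssim\alpha^{1/2}\qquad(-1/2\le z\le1/2).
\end{equation}

The quantity $[w(z)]$ is the norm of an analytic function with values in a Hilbert space, so its logarithm is subharmonic. In the upper or lower half of the disc $|z|<1/2$, the harmonic measure of the semicircle seen from $z$ is $O(|z|)$. Thus \eqref{disc}, \eqref{segment} and the two-constants theorem give $[w(z)]\lesssim\alpha^{1/2}H^{C|z|}$. Cauchy's formula on the circle $|z|=1/(8\log H)$ yields
$$[u^1]=[w'(0)]\lesssim\alpha^{1/2}\log H\lesssim\alpha^{1/2}\big([u^1]^{1/2}+\log(2L)\big).$$
Since $[u^1]$ is finite, it follows that $[u^1]\lesssim\alpha+\alpha^{1/2}\log(2L)\lesssim L^\varepsilon$.

\medskip\noindent\emph{Step 3: the bounded case.} The function $D^2_kg$ is $\mathcal F^2_k$-measurable. Therefore
$$\int h\,\Pi(f,g)=\sum_k\int h\,u^1_k\,D^2_kg=\sum_k\int h\,(u^1_k-u^1_{k-1})D^2_kg+\sum_k\int u^1_{k-1}\,D^2_kh\,D^2_kg .$$
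This is at most $\sqrt2\,[u^1]+\alpha$ in modulus, which proves \eqref{goal}. Taking $h=1$ and $h=1+\one_E/|E|$, we get $|\int_E\Pi(f,g)|\lesssim|E|^{1-\varepsilon}$ for every set $E$. The choice $E=\{\pm\Pi(f,g)>t\}$ gives $|E|\lesssim t^{-1/\varepsilon}$, so all the moments are bounded.

\medskip\noindent\emph{Step 4: the general case.} Let $\tau_{-1}=0$. For $a\ge0$ let $\tau_a$ be the first $k$ with $|u^0_k|\ge2^a$, or $K$ if there is none. Put $f^a=u^0_{\tau_a}-u^0_{\tau_{a-1}}$. Then $S_1f^a\le1$ and $|f^a|\le2^{a+2}$, so $\|\Pi(f^a,g)\|_{2q}\lesssim2^a$ by Step 3. For $a\ge1$, the function $\Pi(f^a,g)$ vanishes outside the set $\{\max_k|u^0_k|\ge2^{a-1}\}$. This set has measure $O(2^{-4qa})$, because $S_1f\le1$. By H\"older's inequality $\|\Pi(f^a,g)\|_q\lesssim2^{-a}$, and we sum over $a$.
\end{proof}

Because all the moments are controlled, the case of two colours implies the general one.

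\begin{prop}\label{prop:many}
For $2\le q<\infty$,
$$\Big\|\max_{t\le K}\Big|\sum_{k\le t}D^1_kf_1\prod_{j=2}^nE^j_kf_j\Big|\Big\|_q\lesssim\|f_1\|_{20q}\prod_{j=2}^n\|f_j\|_\infty .$$
\end{prop}

\begin{proof}
Normalize the norms on the right to be $1$. For $s\le t$ put
\begin{gather*}
Y^j_t=E^j_tf_j,\qquad Y^j_{s,t}=Y^j_t-Y^j_s,\qquad\Pi^j_{s,t}=\sum_{s<l<k\le t}D^j_lf_j\,D^1_kf_1\quad(j\ge2),\\
v^j_t=\sum_{k\le t}|D^j_kf_j|^2,\qquad\omega(s,t)=\sum_{j=1}^n(v^j_t-v^j_s),\qquad V=1+\omega(0,K).
\end{gather*}
Then $\|V\|_{10q}\lesssim1$. We claim that there is a function $Z\ge1$, with $\|Z\|_r\lesssim1$ for all $r<\infty$, such that for all $s\le t$
\begin{equation}\label{holder}
|Y^j_{s,t}|\lesssim ZV\omega(s,t)^{2/5},\qquad|\Pi^j_{s,t}|\lesssim ZV^2\omega(s,t)^{4/5}.
\end{equation}

For a dyadic interval $I\subset[0,\infty)$ define, with the convention $0/0=0$,
$$f_j^I=\sum_{k\le K}\frac{|I\cap(v^j_{k-1},v^j_k)|}{v^j_k-v^j_{k-1}}\,D^j_kf_j,\qquad\rho(I)=|I|^{2/5}(1+\sup I).$$
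The coefficient of $D^j_kf_j$ is $\mathcal F^j_{k-1}$-measurable and lies in $[0,1]$. So $f^I_j$ is a martingale transform, and $S_jf_j^I\le|I|^{1/2}$. Let $\Pi^j$ be the paraproduct of Proposition \ref{prop:two} for the colours $(j,1)$, and set
$$Z=1+\sup_{j,\,I}\frac{|f_j^I|}{\rho(I)}+\sup_{j\ge2,\ I,\,I'}\frac{|\Pi^j(f_j^I,f_1^{I'})|}{\rho(I)\rho(I')} .$$
For $r>10$ we have $\sum_I(|I|^{1/2}/\rho(I))^r<\infty$. We bound the suprema by $\ell^r$ norms and get $\|Z\|_r\lesssim1$ from Burkholder's inequality and Proposition \ref{prop:two}.

Now fix a point. Let $I$ and $I'$ run over the maximal dyadic subintervals of $(v^j_s,v^j_t)$ and of $(v^1_s,v^1_t)$. At this point $\sum_ID^j_kf_j^I=\one_{s<k\le t}\,D^j_kf_j$, and likewise for $I'$. Hence $Y^j_{s,t}=\sum_If^I_j$ and $\Pi^j_{s,t}=\sum_{I,I'}\Pi^j(f_j^I,f_1^{I'})$. Each family has at most two intervals of any given length, so $\sum_I\rho(I)+\sum_{I'}\rho(I')\lesssim V\omega(s,t)^{2/5}$. This proves \eqref{holder}.

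The rest of the argument is pointwise. Let $\Gamma(Y)=Y^2\cdots Y^n$ be the product of the last $n-1$ components, which lie in $[-1,1]$. Put
$$\Xi_{s,t}=\Gamma(Y_s)Y^1_{s,t}+\sum_{j\ge2}\partial_j\Gamma(Y_s)\Pi^j_{s,t}.$$
The sum to be estimated is $\sum_{k\le t}\Xi_{k-1,k}$. For $s\le u\le t$ we have $\Pi^j_{s,t}=\Pi^j_{s,u}+\Pi^j_{u,t}+Y^j_{s,u}Y^1_{u,t}$, and therefore
\begin{align*}
\Xi_{s,u}+\Xi_{u,t}-\Xi_{s,t}={}&\Big(\Gamma(Y_u)-\Gamma(Y_s)-\sum_{j\ge2}\partial_j\Gamma(Y_s)Y^j_{s,u}\Big)Y^1_{u,t}\\
&+\sum_{j\ge2}\big(\partial_j\Gamma(Y_u)-\partial_j\Gamma(Y_s)\big)\Pi^j_{u,t}.
\end{align*}
By \eqref{holder} this is $O(Z^3V^3\omega(s,t)^{6/5})$. In a partition of $[0,t]$ with $r$ interior points, some interior point has neighbours $s',t'$ with $\omega(s',t')\le2V/r$. Start from the partition by all the integers and remove such points one at a time. We get
$$\Big|\sum_{k\le t}\Xi_{k-1,k}\Big|\lesssim|\Xi_{0,t}|+Z^3V^3\sum_{r\ge1}(V/r)^{6/5}\lesssim Z^3V^5 .$$
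Finally $\|Z^3V^5\|_q\le\|Z\|_{6q}^3\|V\|_{10q}^5\lesssim1$.
\end{proof}

By multilinearity, the proposition also holds for complex functions.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Replacing $A_j$ by $2^{k_0}A_j$, we may assume that $k_0=0$. We may also assume that $\int\phi^1=0$ and that the $f_j$ are Borel functions bounded by $1$. For $x\in\R^d$ and $z=(z_1,\dots,z_n)\in\R^{nd}$ let
$$g_j(z)=f_j\Big(x+\sum_lA_l^tz_l\Big)\one_{[-1,2]^{nd}}(z).$$
Let $\Psi^j_k$ be convolution with $2^{kd}\phi^j(2^k\,\cdot)$ in the variable $z_j$. For $k\ge0$ and $z\in[0,1)^{nd}$ we have $\Psi^j_kg_j(z)=\Phi^j_{-k}f_j(x+\sum_lA_l^tz_l)$. It is enough to prove, uniformly in $x$, that
\begin{equation}\label{lift}
\Big\|\sup_{t\ge0}\Big|\sum_{k=0}^tc_{-k}\prod_{j=1}^n\Psi^j_kg_j\Big|\Big\|_{L^q([0,1)^{nd})}\lesssim1 .
\end{equation}
Indeed $|\sum_lA_l^tz_l|\lesssim\ell(Q)$, so the theorem follows by integrating the $q$-th power of \eqref{lift} over $x\in CQ$.

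Let $\E^j_k$ be averaging in $z_j$ over the dyadic cubes of side $2^{-k}$, and let $\D_k=\E^1_k-\E^1_{k-1}$. The square function estimate of Jones, Seeger and Wright \cite{JSW}, applied in the variable $z_j$, says that
\begin{equation}\label{jsw}
\Big\|\Big(\sum_k\big|\Psi^j_kg-({\textstyle\int}\phi^j)\,\E^j_kg\big|^2\Big)^{1/2}\Big\|_r\lesssim\|g\|_r,\qquad1<r<\infty .
\end{equation}
For $j=1$ this is the Littlewood--Paley inequality. By Cauchy--Schwarz in $k$, we may thus replace $\Psi^j_kg_j$ by $(\int\phi^j)\E^j_kg_j$ in \eqref{lift}, for every $j\ge2$.

Since $\int\phi^1=0$, the operator $\Psi^1_k$ and its adjoint map the indicator of a cube to a bounded function supported within distance $C2^{-k}$ of its boundary. This gives $|\E^1_0\Psi^1_kg_1|\lesssim2^{-k}$. It also gives the case $l\le k$ of
$$\|\Psi^1_k\D_l\|_{2\to2}+\|\D_l\Psi^1_k\|_{2\to2}\lesssim2^{-|k-l|/2},$$
and the case $l>k$ follows from the smoothness of $\phi^1$. Consequently $\|\D_{k+i}\Psi^1_k\D_l\|_{2\to2}\lesssim2^{-|i|/4-|k-l|/4}$. For $i\in\Z$ put
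$$G_i=\sum_{k\ge0}c_{-k}\D_{k+i}\Psi^1_kg_1 .$$
Orthogonality and Schur's test give $\|G_i\|_2\lesssim2^{-|i|/4}$. The Burkholder and Fefferman--Stein inequalities, together with \eqref{jsw}, give $\|G_i\|_r\lesssim1$ for $1<r<\infty$. By H\"older's inequality, $\|G_i\|_{20q}\lesssim2^{-\delta|i|}$ for some $\delta>0$.

Now $c_{-k}\Psi^1_kg_1=c_{-k}\E^1_0\Psi^1_kg_1+\sum_{i>-k}\D_{k+i}G_i$, and the first terms are summable in $k$. It remains to see that, for each $i$,
$$\Big\|\sup_t\Big|\sum_{0\le k\le t,\ k>-i}\D_{k+i}G_i\prod_{j\ge2}\E^j_kg_j\Big|\Big\|_{L^q([0,1)^{nd})}\lesssim\|G_i\|_{20q}.$$
Identify $z\in[0,1)^{nd}$ with its binary digits, and give the digits of $z_j$ the colour $j$. To the $d$ digits of generation $s\ge1$ of $z_j$, assign the date $s$ if $j\ge2$ and the date $s-i+\frac12$ if $j=1$. List all the digits by increasing date. Then $\D_{k+i}$ is a sum of $d$ consecutive differences of colour $1$, during which the expectation of colour $j\ge2$ equals $\E^j_k$. So the required estimate follows from Proposition \ref{prop:many}.
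\end{proof}

\section{The study of $U$ with Calder\'on--Zygmund decompositions}\label{sec:CZ}

Until the last paragraph of this section, $p<\infty$ and \eqref{norm} holds. Each single term of $U$ is bounded on $(L^\infty)^n$, and $\max_j\|A_j\|\simeq\kappa$. We estimate $O(\Lambda)$ scales trivially and apply Theorem \ref{thm:local} to the others. For a cube $Q$ of side $2^{k_1}$ and $2\le q<\infty$, this gives
\begin{equation}\label{loc}
\Big\|\sup_{I\subset(-\infty,k_1]}|U_If|\Big\|_{L^q(Q)}\lesssim\Lambda|Q|^{1/q}\prod_j\|f_j\|_\infty .
\end{equation}
Nothing more will be lost in terms of $A$. The geometric fact that we need is the following.

\begin{lem}\label{lem:LW}
Let $Q$ be a cube and let $O$ be a Borel set with $|O\cap Q|\le\delta|Q|$, where $\delta<1$. Let $W(Q,O)$ be the set of $x\in Q$ such that each of the $d$ segments $Q\cap(x+\R e_a)$ lies in $O$, up to a set of length zero. Then $|W(Q,O)|\le\delta^{1/d}|O\cap Q|$.
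\end{lem}

\begin{proof}
If $d=1$ the set is empty. If $d\ge2$, rescale so that $|Q|=1$. Each of the $d$ coordinate projections of $W(Q,O)$ has $(d-1)$-dimensional measure at most $|O\cap Q|$. The Loomis--Whitney inequality \cite{LW} gives $|W(Q,O)|\le|O\cap Q|^{d/(d-1)}$.
\end{proof}

\begin{prop}\label{prop:restricted}
Let $0<|\Omega|<\infty$. Suppose that $|f_j|\le\one_\Omega$ for $j\in F$ and $|f_j|\le1$ for $j\notin F$. Then $\|Uf\|_q\lesssim\Lambda|\Omega|^{1/q}$ for $2d+1<q<\infty$.
\end{prop}

\begin{proof}
Null sets are ignored. For $i\ge1$ and $j\in F$, let $\mathcal P_{j,i}$ be the family of maximal dyadic $j$-cubes in which $\Omega$ has density greater than $2^{-i}$. Each of these families covers $\Omega$. The sets
$$O_i=\bigcup_{j\in F}\ \bigcup_{P\in\mathcal P_{j,i}}5P$$
increase with $i$, eventually contain any given bounded set, and satisfy $|O_i|\lesssim2^i|\Omega|$.

Let $\mathcal Q_i$ be the family of maximal ordinary dyadic cubes in which $O_i$ has density greater than $2^{-d}4^{-di}$. In such a cube the density is at most $4^{-di}$. Put
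$$V_i=\bigcup_{Q\in\mathcal Q_i}Q\supset O_i,\qquad W_i=\bigcup_{Q\in\mathcal Q_i}W(Q,O_i).$$
The choice of $\mathcal Q_i$ and Lemma \ref{lem:LW} give
$$|V_i|\lesssim2^{(2d+1)i}|\Omega|,\qquad|W_i|\le4^{-i}|O_i|\lesssim2^{-i}|\Omega| .$$
Let $2^{\tau_i(x)}$ be the side of the cube of $\mathcal Q_i$ that contains $x$. Set $\tau_i=-\infty$ outside $V_i$, and $\tau_0=-\infty$. Then $\tau_i(x)$ increases to $+\infty$, so $U=\sum_{i\ge0}U^i$, where
$$U^ig(x)=U_{(\tau_i(x),\tau_{i+1}(x)]}\,g(x).$$
Apply \eqref{loc} to each cube of $\mathcal Q_{i+1}$. For all bounded $g_1,\dots,g_n$ and $2\le r<\infty$ we obtain
\begin{equation}\label{Ui}
\|U^ig\|_r\lesssim\Lambda\big(2^{(2d+1)i}|\Omega|\big)^{1/r}\prod_j\|g_j\|_\infty .
\end{equation}
This settles the term $i=0$. Let $i\ge1$. H\"older's inequality and \eqref{Ui} with $r=(4d+4)q$ give
\begin{equation}\label{onW}
\|U^if\|_{L^q(W_i)}\lesssim\Lambda2^{-i/(2q)}|\Omega|^{1/q}.
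\end{equation}

For $j\in F$, let $Z_j$ be the set of $x$ such that every $P\in\mathcal P_{j,i}$ with $x\in3P$ has $\ell(P)<2^{\tau_i(x)}$. We claim that the sets $Z_j$ cover the complement of $W_i$. Suppose that $x$ lies in none of them. Then $x\in O_i$, so $x$ belongs to some $Q\in\mathcal Q_i$. Given $a\le d$, use \eqref{norm} to choose $j\in F$ such that $e_a$ is a column of $A^t_j$. There is $P\in\mathcal P_{j,i}$ with $x\in3P$ and $\ell(P)\ge\ell(Q)$. Hence
$$x+[-\ell(Q),\ell(Q)]\,e_a\subset5P\subset O_i .$$
So $x\in W_i$, which proves the claim.

To estimate $U^if$ on $Z_j$, write
$$f_j=g+\sum_{P\in\mathcal P_{j,i}}b_P,\qquad b_P=\Big(f_j-\frac1{|P|}\int_Pf_j\Big)\one_P .$$
By maximality of the cubes, $\|g\|_\infty\lesssim2^{-i}$ and $\|b_P\|_1\lesssim2^{-i}|P|$. The contribution of $g$ is estimated by \eqref{Ui} with $r=q$. If $x\in Z_j$, $k>\tau_i(x)$ and $2^k<\ell(P)$, then $x\notin3P$, and $\Phi^j_kb_P(x)=0$ by \eqref{supp}. The other factors of $U$ are bounded, so Lemma \ref{lem:tail} shows that the $b_P$ contribute $O(2^{-i}(2^i|\Omega|)^{1/q})$ in $L^q(Z_j)$. Altogether
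\begin{equation}\label{onZ}
\|U^if\|_{L^q(Z_j)}\lesssim\Lambda2^{-i+(2d+1)i/q}|\Omega|^{1/q}.
\end{equation}
Both \eqref{onW} and \eqref{onZ} are summable in $i$.
\end{proof}

We now take Schwartz functions $f_j\in X_j$, with $\|f_j\|_\infty\le1$ for $j\notin F$. For $j\in F$ we define a maximal function $\mathcal N_j$ as follows. If $X_j$ is a Lebesgue space, it is the maximal function of $|f_j|$ over the dyadic $j$-cubes. If $X_j$ is a Hardy space, $\mathcal N_j\circ A_j^t$ is the grand maximal function of $f_j\circ A^t_j$. Then $\|\mathcal N_j\|_{p_j}\lesssim\|f_j\|_{X_j}$ in case (i), and $\|\mathcal N_j\|_{p_j,\infty}\lesssim\|f_j\|_{X_j}$ in case (ii).

Let $\Omega_{j,a}=\{\mathcal N_j>2^a\}$, which is empty for large $a$. The Calder\'on--Zygmund decomposition at all heights gives
\begin{equation}\label{atoms}
f_j=\sum_{a\in\Z}f_{j,a},\qquad|f_{j,a}|\lesssim2^a\one_{\Omega_{j,a}},\qquad f_{j,a}=\sum_Pb_P .
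\end{equation}
Here the $P$ are fixed dilates of pairwise disjoint $j$-cubes contained in $\Omega_{j,a}$, we have $|b_P|\lesssim2^a\one_P$, and the moments of $b_P$ vanish up to order $N_0$. For Hardy spaces this is the construction of the atomic decomposition in \cite[Chapter III, \S2]{St}, applied to $f_j\circ A_j^t$. For Lebesgue spaces one takes $f_{j,a}=g^{a+1}-g^a$. Here $g^a$ equals $f_j$ outside $\Omega_{j,a}$, and on each maximal dyadic $j$-cube of $\Omega_{j,a}$ it is the orthogonal projection of $f_j$ on the polynomials of degree at most $N_0$.

For $\mathbf a=(a_j)_{j\in F}$, let $U_{\mathbf a}$ be the function obtained from $Uf$ by replacing each $f_j$, $j\in F$, by $f_{j,a_j}$. The first series in \eqref{atoms} converges in $L^\infty$, so $Uf=\sum_{\mathbf a}U_{\mathbf a}$. Let $\mu_-$ and $\mu_+$ be the smallest and the largest of the numbers $|\Omega_{j,a_j}|$. If $\mu_-=0$, then $U_{\mathbf a}=0$.

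\begin{lem}\label{lem:piece}
If $\mu_->0$, then for $p/2\le q<\infty$ and $\varepsilon>0$,
$$\|U_{\mathbf a}\|_q\lesssim\Lambda\,\mu_-^{1/q}\,(\mu_+/\mu_-)^\varepsilon\prod_{j\in F}2^{a_j}.$$
\end{lem}

\begin{proof}
Take $r>\max(q,2d+1,1/\varepsilon)$. Proposition \ref{prop:restricted}, with $\Omega=\bigcup_j\Omega_{j,a_j}$, gives $\|U_{\mathbf a}\|_r\lesssim\Lambda\mu_+^{1/r}\prod_j2^{a_j}$. Choose $j$ with $|\Omega_{j,a_j}|=\mu_-$, and let $E$ be the union of the sets $3P$ over the cubes of $f_{j,a_j}$. Then $|E|\lesssim\mu_-$, and H\"older's inequality gives the estimate on $E$. Outside $E$ we bound the other factors in $L^\infty$ and use \eqref{supp} and Lemma \ref{lem:tail}. That lemma applies by the choice of $N_0$.
\end{proof}

\begin{proof}[Proof of the upper bound of Theorem \ref{thm:main} for the model operators]
\emph{Cases {\rm(i)} and {\rm(ii)}.} Fix $\varepsilon>0$ with $2n\varepsilon<\min_{j\in F}1/p_j$. For $j\in F$ and $u\in\Z$ let
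$$\alpha_j(u)=2^{u/p_j}\sup\{2^a:\ 2^u\le|\Omega_{j,a}|<2^{u+1}\},\qquad\beta(u)=\prod_{j\in F}\ \sup_{v\in\Z}2^{-\varepsilon|v|}\alpha_j(u+v),$$
where $\sup\emptyset=0$. We have $\|\alpha_j\|_{\ell^{p_j}}\lesssim\|\mathcal N_j\|_{p_j}$ and $\|\alpha_j\|_{\ell^\infty}\le\|\mathcal N_j\|_{p_j,\infty}$. By H\"older's inequality, $\prod_{j\in F}\|f_j\|_{X_j}$ therefore controls $\|\beta\|_{\ell^p}$ in case (i) and $\|\beta\|_{\ell^\infty}$ in case (ii). Also $\beta(u)\le2^{n\varepsilon|u-w|}\beta(w)$.

Let $G_u$ be the sum of the $|U_{\mathbf a}|$ with $2^u\le\mu_-<2^{u+1}$. Group its terms according to the integers $v_j\ge0$ such that $2^{u+v_j}\le|\Omega_{j,a_j}|<2^{u+v_j+1}$. Within a group, the sums over the $a_j$ are geometric. With $\theta=\min(1,q)$, Lemma \ref{lem:piece} gives
$$\|G_u\|_q^\theta\lesssim\sum_{(v_j)}\Big(\Lambda2^{u/q}\prod_{j\in F}2^{\varepsilon v_j-(u+v_j)/p_j}\alpha_j(u+v_j)\Big)^\theta\lesssim\big(\Lambda2^{u/q-u/p}\beta(u)\big)^\theta .$$
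We use this with $q=p/2$ and with $q=2p$. For each $w\in\Z$ we get
$$\Big\|\sum_{u\le w}G_u\Big\|_{p/2}\lesssim\Lambda2^{w/p}\beta(w),\qquad\Big\|\sum_{u>w}G_u\Big\|_{2p}\lesssim\Lambda2^{-w/(2p)}\beta(w).$$
By Chebyshev's inequality, the decreasing rearrangement of $Uf$ satisfies
$$(Uf)^*(2^w)\lesssim\Lambda2^{-w/p}\beta(w).$$
Thus $\|Uf\|_p\lesssim\Lambda\|\beta\|_{\ell^p}$ and $\|Uf\|_{p,\infty}\lesssim\Lambda\|\beta\|_{\ell^\infty}$, as required.

\emph{Case {\rm(iii)}.} Let $\|f_j\|_\infty\le1$ and let $Q$ be a cube. Put $\lambda_+=\max_j\|A_j\|$ and $\lambda_-=\min_j\|A_j^{-1}\|^{-1}$, so that $\kappa=\lambda_+/\lambda_-$. By Theorem \ref{thm:local}, the scales with $2^k\lambda_+\le\ell(Q)$ contribute $O(1)$ to the mean oscillation of $Uf$ on $Q$. Since $|\nabla\Phi^j_kf_j|\lesssim(2^k\lambda_-)^{-1}$, so do the scales with $2^k\lambda_->\ell(Q)$. There remain $O(\Lambda)$ bounded terms.
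\end{proof}

\section{From the model operators to general multipliers}\label{sec:dec}

We use the usual expansion of a symbol into paraproducts \cite{CM}. We carry it out on the kernel side, in order to obtain compactly supported bumps.

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $D=nd\ge2$ and $m\in\mathcal M_N$. The value $T_{m,A}f(x)$ is the pairing of the distribution $\check m$ with the Schwartz function $y\mapsto\prod_jf_j(x-A_j^ty_j)$.

Write $m=\sum_{a=1}^Di\eta_am_a$, where $\eta_a$ now denotes a scalar coordinate and $m_a=-i\eta_am/|\eta|^2$. Then $\check m=\sum_a\partial_a\mathcal K_a$ with $\mathcal K_a=\check m_a$. We have $|\partial^\alpha m_a(\eta)|\lesssim|\eta|^{-1-|\alpha|}$. A dyadic decomposition in $\eta$ shows that $\mathcal K_a$ is a locally integrable function with
$$|\partial^\alpha\mathcal K_a(y)|\lesssim|y|^{1-D-|\alpha|},\qquad|\alpha|\le N-D .$$

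Choose a smooth $\zeta$, supported in $\{1/8\le|y|\le1/2\}$, with $\sum_k\zeta(2^{-k}y)=1$ for $y\ne0$. Choose $\vartheta\in C_c^\infty((-1,1)^d)$ equal to $1$ on $[-1/2,1/2]^d$. Expansion in Fourier series on $[-\pi,\pi]^D$ gives
$$2^{k(D-1)}\mathcal K_a(2^ky)\zeta(y)=\sum_{\nu\in\Z^D}c_{a,k,\nu}\Theta_\nu(y),\qquad\Theta_\nu(y)=e^{i\nu\cdot y}\prod_{j=1}^n\vartheta(y_j),$$
with $|c_{a,k,\nu}|\lesssim(1+|\nu|)^{D-N}$. Therefore, in the sense of tempered distributions,
$$\check m=\lim_{K\to\infty}\ \sum_{a,\nu}\ \sum_{|k|\le K}c_{a,k,\nu}\,2^{-kD}(\partial_a\Theta_\nu)(2^{-k}\,\cdot).$$
Each $\partial_a\Theta_\nu$ is $O((1+|\nu|)^{n(N_0+2)})$ times a tensor product of $n$ bumps, one of which has integral zero. So $T_{m,A}f$ is a pointwise limit of series of model operators, with coefficients $O((1+|\nu|)^{D-N+n(N_0+2)})$.

The space $Y$ has an equivalent quasi-norm of which some positive power is subadditive. For $N$ large we can therefore sum the bounds of Section \ref{sec:CZ} over $a$ and $\nu$, and let $K\to\infty$ by Fatou's lemma. Together with Proposition \ref{prop:lower}, this proves the theorem.
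\end{proof}

Corollary \ref{cor:scalar} is the special case $A_j=\lambda_jI$.

\begin{proof}[Proof of Corollary \ref{cor:sing}]
Suppose that the inclusion of kernels holds. Then $|A_l\xi|\le C_A\max_{j\in F}|A_j\xi|$ for all $l$ and $\xi$. Write $A_j=O_jS_j$, with $O_j$ orthogonal and $S_j$ positive semidefinite, and put $A_j^\varepsilon=O_j(S_j+\varepsilon I)$. Since $|A^\varepsilon_j\xi|\simeq|A_j\xi|+\varepsilon|\xi|$, the numbers $\kappa(A^\varepsilon)$ stay bounded as $\varepsilon\to0$. By dominated convergence $T_{m,A^\varepsilon}f\to T_{m,A}f$ pointwise. Theorem \ref{thm:main} and Fatou's lemma give the estimate.

Conversely, let $\xi$ be a unit vector in $\bigcap_{j\in F}\ker A_j$ with $A_l\xi\ne0$, and let $e=A_l\xi/|A_l\xi|$. Multiply all the matrices on the right by a matrix that contracts $\xi^\perp$ and stretches $\xi$. This does not change the operator norm. We can arrange in this way that $\|A_j\|\le1$ for $j\in F$ and that $A_l\xi=\lambda e$, with $\lambda$ as large as we like. The computation of Proposition \ref{prop:lower}, with $\zeta_j=0$, shows that for $m(\eta)=\eta_l\cdot e/|\eta|$ the norm is $\gtrsim\log\lambda$. Hence it is infinite.
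\end{proof}

We have made no attempt to minimize $N$. It remains to find the least smoothness of $m$ under which Theorem \ref{thm:main} holds.

\end{document}
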